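\documentclass[a4paper,11pt]{article}
\usepackage[margin=1.1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{assumption}[thm]{Assumption}
\theoremstyle{remark}
\newtheorem{rmk}[thm]{Remark}
\newcommand{\EE}{\mathbb{E}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\TT}{\mathbb{T}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\aA}{\mathcal{A}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\eE}{\mathcal{E}}
\newcommand{\fF}{\mathcal{F}}
\newcommand{\gG}{\mathcal{G}}
\newcommand{\lL}{\mathcal{L}}
\newcommand{\nN}{\mathcal{N}}
\newcommand{\oO}{\mathcal{O}}
\newcommand{\eps}{\varepsilon}
\newcommand{\md}{\mathrm{d}}
\newcommand{\Cov}{\operatorname{Cov}}

\title{Mean curvature flow from Glauber--Kawasaki dynamics:\\
the sharp range of reaction rates}
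\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We consider the exclusion process on the discrete torus of side $N$, run at
rate $N^2$, together with spin flips at rate $K$ whose mean is a balanced
bistable function. The phase boundary is known to move by mean curvature when
$K$ diverges like a logarithm or a small power of $N$. For flip rates with the
symmetries of the lattice and $d\ge3$, we show that it does so for all
$K\ll N^{4/3}$, and that this range is sharp. At $K\asymp N^{4/3}$ the limit
is mean curvature flow with an explicit forcing, which is not determined by
the hydrodynamic equation. For larger $K$, a non-zero forcing makes one phase
take over instantly. For $d=2$ we obtain convergence for
$K\ll N^{4/3}(\log N)^{-8}$. The results hold past singularities, and need
neither attractiveness nor reversibility. The proof uses a corrected density,
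in the spirit of the functional correctors of Xu, Zhao and Zhou.
\end{abstract}

\tableofcontents

\section{Introduction}

This article is about the motion of phase boundaries in the Glauber--Kawasaki
dynamics. This is the Markov process $\eta^N$ on $\{0,1\}^{\TT_N^d}$, with
$\TT_N^d=(\ZZ/N\ZZ)^d$ and $d\ge2$, generated by $N^2L_E+KL_G$, where
\[
 L_E\Phi=\sum_{\{x,y\}}\big(\Phi(\eta^{xy})-\Phi(\eta)\big),\qquad
 L_G\Phi=\sum_x c(\eta_{x+\cdot})\big(\Phi(\eta^{x})-\Phi(\eta)\big).
\]
The first sum runs over nearest neighbour bonds, $\eta^{xy}$ is $\eta$ with two
values exchanged, and $\eta^x$ is $\eta$ flipped at $x$. The rate $c\ge0$
depends only on the sites of a box $Q=\{|i|_\infty\le r_0\}$, $r_0\ge1$. We
call it \emph{symmetric} if it is invariant under permutations and reflections
of the coordinates.

We identify a function $\Phi$ of $\eta$ with its multilinear extension. Thus
$\Phi(u)$ is its mean under the product measure with profile $u$. We write
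$D_x=\partial/\partial\eta_x$. Put $F_x=(1-2\eta_x)c(\eta_{x+\cdot})$ and
$F=F_0$, and let $f(\rho)$ be the value of $F$ at the constant profile $\rho$.

\begin{assumption}\label{as:f}
The function $f$ has exactly three zeros in $[0,1]$, namely
$0<\rho_-<\rho_*<\rho_+<1$. They satisfy $f'(\rho_\pm)<0<f'(\rho_*)$ and
$\int_{\rho_-}^{\rho_+}f=0$.
\end{assumption}

Let $m$ be the increasing solution of $m''+f(m)=0$ with $m(\pm\infty)=\rho_\pm$
and $m(0)=\rho_*$. For fixed $K$, De Masi, Ferrari and Lebowitz \cite{DFL86}
proved that the particle density converges to the solution of
$\partial_tu=\Delta u+Kf(u)$. As $K\to\infty$, this equation develops
interfaces of width $K^{-1/2}$ that move by mean curvature. To obtain that
motion directly from the particles, one lets $K=K(N)$ diverge. An interface is
then
\[
 n=N/\sqrt K
\]
lattice sites thick, so the question makes sense for all $1\ll K\ll N^2$.

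The known results cover the lower end of this range. Katsoulakis and Souganidis
\cite{KS94} and Bonaventura \cite{Bon95} treated particular nearest neighbour
rates by correlation functions, with $K$ up to a small power of $N$. The first
of these works goes past singularities. General rates were treated by Funaki
and Tsunoda \cite{FT19} using relative entropy, and this was extended to speed
change and non-gradient exchange dynamics in \cite{FvMST23,Fun24a}. There $K$
is at most of order $\log N$. Huang and Durrett \cite{HD21} used duality, again
with a logarithmic relation between the scales. To our knowledge, it has
remained open how large $K$ may be.

We answer this for symmetric rates in $d\ge3$. Let $F^s=e^{sL_E}F$, with
exchanges on the whole of $\ZZ^d$, and define
\begin{equation}\label{e:coeff}
\begin{gathered}
 A(\rho)=\int_0^\infty\sum_x\Cov_\rho(F_x,D_xF^s)\,\md s,\qquad
 G(\rho)=\int_0^\infty\sum_{\{x,y\}}D_xD_yF^s(\rho)\,\md s,\\
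 B(\rho)=\frac1{2d}\sum_{i\ne j}(i\cdot j)D_iD_jF(\rho)-\frac{G(\rho)}d,\qquad
 E(\rho)=\frac1{2d}\sum_i|i|^2D_iF(\rho).
\end{gathered}
\end{equation}
The integrands are $O(s^{-d/2})$ by \eqref{e:pair} below, so these are well
defined polynomials in $\rho$. Set
\begin{equation}\label{e:beta}
 g=A(m)+B(m)(m')^2+E(m)m'',\qquad
 \beta=\frac{\int_\RR g\,m'}{\int_\RR (m')^2}.
\end{equation}
Throughout, $\eta^N_0$ has independent coordinates with means $u_0(x/N)$, where
$u_0:\TT^d\to[0,1]$ is continuous. We write
$\mu_t^N=N^{-d}\sum_x\eta_t^N(x)\delta_{x/N}$.

\begin{thm}\label{thm:main}
Let $K\to\infty$, and suppose that one of the following holds:
\begin{enumerate}
\item[(i)] $d\ge3$, $c$ is symmetric, and $K^{3/2}/N^2\to\theta\in[0,\infty)$;
\item[(ii)] $d=2$, $c$ is symmetric, and $K=o(N^{4/3}(\log N)^{-8})$;
\item[(iii)] $d\ge2$, $c$ is arbitrary, and $K=o(N)$.
\end{enumerate}
Put $b=\theta\beta$ in case (i) and $b=0$ otherwise. Let $\phi$ be the
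viscosity solution on $\TT^d$ of
\begin{equation}\label{e:levelset}
 \partial_t\phi=|\nabla\phi|\Big(\operatorname{div}
 \frac{\nabla\phi}{|\nabla\phi|}+b\Big),\qquad \phi(0)=u_0-\rho_*.
\end{equation}
Then, for every $t>0$ and every continuous $\varphi$ with support in
$\{\pm\phi(t)>0\}$, we have $\int\varphi\,\md\mu_t^N\to\rho_\pm\int\varphi$ in
probability.
\end{thm}

In other words, the dense phase has outer normal velocity $-H+b$, where $H$ is
the sum of the principal curvatures and is positive for balls. The next
statement shows that the exponent $4/3$ cannot be improved.

\begin{thm}\label{thm:sharp}
Let $d\ge3$.
\begin{enumerate}
\item Suppose that $c$ is symmetric, $\beta>0$, and $u_0>\rho_*$ somewhere. If
$K/N^{4/3}\to\infty$ and $K\le N^{2-\kappa}$ for some $\kappa>0$, then for
every $t>0$ the measure $\mu_t^N$ converges weakly, in probability, to
$\rho_+\,\md x$ on the whole torus.
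\item Let $f=-(\rho-\rho_-)(\rho-\rho_*)(\rho-\rho_+)$ satisfy
Assumption~\ref{as:f}, with $\rho_*\ne\frac12$. There are symmetric rates
$(c^\lambda)_{\lambda\ge0}$, all with reaction term $f$, for which $\beta$ is a
non-constant affine function of $\lambda$.
\end{enumerate}
\end{thm}

\begin{rmk}
Exchanging particles and holes changes the sign of $\beta$, so the first
assertion has a counterpart for $\beta<0$. By the second, systems with the same
hydrodynamic equation can have different sharp interface limits as soon as
$K\asymp N^{4/3}$.
\end{rmk}

\begin{rmk}
We do not identify the threshold when $d=2$, when $c$ is not symmetric, or when
$\beta=0$. The last case includes rates that are invariant under the exchange
of particles and holes. Theorem~\ref{thm:main} applies in these cases, but we
make no claim that it is optimal there.
\end{rmk}

We now describe the strategy. In units where the interface has width one, the
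torus has side $R=\sqrt K$ and the velocity due to curvature is $1/R$. Two
things compete with it. Correlations between neighbouring sites change the
reaction term by $n^{-2}$, and $1/R=n^{-2}$ exactly when $K=N^{4/3}$. The
density also fluctuates by $n^{-d/2}$, which in low dimensions is far larger
than $1/R$. So neither can simply be estimated.

We use a corrected observable, in the spirit of Xu, Zhao and Zhou \cite{XZZ},
who build on Funaki
\cite{Fun95}. They study the interface of the one dimensional stochastic
Allen--Cahn equation, where It\^o's formula for the natural observable contains
a term that is too large. They add to the observable the integral of that term
along the fast flow. This cancels it and produces a new term, and they iterate.
Here the observable is the occupation variable, and we replace it by its
conditional mean a fixed time later. This can be written as a similar series of
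correctors, in which the fast flow is the exclusion semigroup. The corrected
density obeys a closed equation up to an error of order $n^{-2}$,
\emph{uniformly over all configurations}, and we can compute that error. The
fluctuations are then absorbed by random correctors added to a barrier.

\medskip

Some other works are related to the result or to the proof.

\medskip\noindent
\textbf{Fast stirring.} The dual process of Section~\ref{sec:dual} goes back to
\cite{DFL86,DP91,DN94}. Corrections of order $n^{-2}$ expressed by the lattice
Green function are known for the critical value of the rapidly stirred contact
process \cite{Kon95,BM14}. The forcing \eqref{e:beta} has the same origin.

\medskip\noindent
\textbf{Fluctuating interfaces.} Gaussian fluctuations of a flat
Glauber--Kawasaki interface, and related stochastic PDEs, are discussed in
\cite{Fun24b}. Sharp interface limits in which the noise survives are proved
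for stochastic Allen--Cahn equations in \cite{XZ26}. In our regime the noise
disappears in the limit, but the correlations do not.

\medskip\noindent
\textbf{Barriers.} Splitting a perturbed front into a local phase and a
decaying part is classical, see \cite{Kap97}. We pass from smooth flows to
\eqref{e:levelset} by the geometric method of \cite{BS98,BN98}.

\subsection*{Notations}

From now on we slow time down by $K$, so $\eta_t=\eta^N_{t/K}$ has generator
$\lL=n^2L_E+L_G$. We always assume that $n\le N\le n^{C_0}$ for some fixed
$C_0$, as is the case in both theorems. We place the site $x$ at $x/n$, and
regard lattice functions as periodic functions on $n^{-1}\ZZ^d$. Distances
between \emph{sites} are still counted in lattice steps.

Let $\nabla_n$ and $\Delta_n$ be the difference operators with mesh $1/n$. Put
$P_t=e^{t\Delta_n}$, with kernel $p_t$, and $S_t=e^{tn^2L_E}$. For bounded $t$,
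\begin{equation}\label{e:heat}
 \|\nabla_n^jP_t\|_{\infty\to\infty}\lesssim(t+n^{-2})^{-j/2},\qquad
 \textstyle\sum_yp_t(x,y)^2\lesssim(1+n^2t)^{-d/2}.
\end{equation}
Let $\aA=\partial_z^2+f'(m)$, and let $\Pi$ be the $L^2$ projection onto $m'$.
The function $m$ and its derivatives converge exponentially at $\pm\infty$. The
spectral gap of $\aA$ (see \cite[Section~5.4]{Hen81}) gives
\begin{equation}\label{e:gap}
 \|e^{t\aA}-\Pi\|_{L^\infty\to L^\infty}\le C_1e^{-c_1t}.
\end{equation}
We fix a time step $\tau\ge2$ so large that $C_1C_2e^{-c_1\tau}\le\frac14$,
where $C_2=2+2\|\Pi\|_{L^\infty\to L^\infty}$. Constants in $\lesssim$ and
$O(\cdot)$ may depend on $\tau$, but never on $n$ or on the configuration. The
flow of $\dot s=f(s)$ is denoted by $Y_t$. Finally, let
\[
 e_n=\begin{cases}n^{-2}&c\text{ symmetric},\ d\ge3,\\
 n^{-2}\log n&c\text{ symmetric},\ d=2,\\ n^{-1}&\text{otherwise},\end{cases}
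 \qquad \delta_n=n^{-(d\wedge3)/2}\log^2n.
\]

\subsection*{Organization of the article}

Section~\ref{sec:conv} constructs the corrected density and states its two
properties, closure and concentration. It also states a comparison theorem, and
deduces the main results from these three statements. Section~\ref{sec:dual}
analyses the dual flow. Section~\ref{sec:props} uses it to prove closure and
concentration. The comparison theorem is proved in Section~\ref{sec:barrier},
and the appendix contains the example of Theorem~\ref{thm:sharp}.

\section{Convergence}\label{sec:conv}

\subsection{Overview of the proof}

A natural candidate for the density at $x$ is $\psi_0(t)=P_t\eta(x)$. It
satisfies $(\partial_t-n^2L_E)\psi_0=0$, so the fast part of the generator acts
on it as the Laplacian. The flips produce $L_G\psi_0=P_tF_\cdot(x)$. This is a
microscopic quantity of order one, and we need to know it to precision $1/R$.
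In analogy with \cite{XZZ}, one can integrate it along the fast flow and repeat:
\[
 \psi_{j+1}(t)=\int_0^tS_{t-s}L_G\psi_j(s)\,\md s,\qquad\text{so that}\qquad
 (\partial_t-n^2L_E)\psi_{j+1}=L_G\psi_j.
\]
Each corrector takes up the term left by the previous one. In contrast with
\cite{XZZ}, a step gains no power of the small parameter, so we keep all of
them. Their sum is the Dyson series of $e^{t\lL}\eta_x$.

\subsection{Construction of the functional correctors}

Given a configuration $\eta$, we therefore define
\[
 H_t(\Phi)=\EE_\eta\Phi(\eta_t),\qquad
 U_t[\eta](x)=\sum_{j\ge0}\psi_j(t)=H_t(\eta_x).
\]
It solves
\begin{equation}\label{e:U}
 \partial_tU=\Delta_nU+f(U)+\cC_t,\qquad \cC_t(x)=H_t(F_x)-f(U_t(x)).
\end{equation}

\begin{thm}\label{thm:closure}
The following hold uniformly in $\eta$.
\begin{enumerate}
\item We have $\|\cC_t\|_\infty\lesssim(1+n^2t)^{-1/2}$ on $[0,2\tau]$. On
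$[\tau,2\tau]$ we have $\|\cC_t\|_\infty\lesssim e_n$ and
$\|\nabla_nU_t\|_\infty\lesssim1$.
\item Let $d\ge3$ and let $c$ be symmetric. Suppose that, along a sequence of
configurations with $n\to\infty$, $U_t(x)\to m(\nu\cdot x-a)$ locally uniformly
on $[\tau,2\tau]\times\RR^d$, where $|\nu|=1$ and $a\in[-\infty,\infty]$. Then
$n^2\cC_t(x)\to g(\nu\cdot x-a)$ locally uniformly on
$(\tau,2\tau]\times\RR^d$.
\end{enumerate}
\end{thm}

We observe the corrected density at multiples of $\tau$. Let $\fF_k$ be the
$\sigma$-field of the process up to time $k\tau$, and put
\[
 U^k=U_\tau[\eta_{k\tau}],\qquad
 \hat U^{k+1}=U_{2\tau}[\eta_{k\tau}],\qquad \xi^k=U^k-\hat U^k.
\]
By the Markov property, $\hat U^{k+1}=\EE[U^{k+1}\mid\fF_k]$. So one passes from
$U^k$ to $U^{k+1}$ by solving \eqref{e:U} on $[\tau,2\tau]$ and then adding the
martingale difference $\xi^{k+1}$.

\begin{thm}\label{thm:conc}
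Uniformly in $\eta$ and $t\le2\tau$, for all real weights $\omega$,
\begin{equation}\label{e:var}
 \operatorname{Var}_\eta\Big(\sum_x\omega_x\eta_t(x)\Big)
 \lesssim\log n\sum_x\omega_x^2.
\end{equation}
Moreover, $\PP(\|\xi^{k+1}\|_\infty>\delta_n\mid\fF_k)\lesssim_pn^{-p}$ for
every $p$.
\end{thm}

Let $\eE$ be the event that $\|\xi^k\|_\infty\le\delta_n$ for all $k\le N^3$.
Then $\PP(\eE)\to1$. All steps below are understood to satisfy $k\le N^3$.

We next fix a length scale $R=R_n\to\infty$, which need not be the period
$\sqrt K$, and set
\[
 \ell=\log^2R,\qquad \delta=R^{-1/2}(\log R)^{-4}.
\]
We require that $2\delta_n\le\delta$ and that one of the following holds:
\begin{equation}\label{e:regime}
\begin{aligned}
 &Re_n\to0,&&\text{and then } b=0;\\
 &d\ge3,\ c\text{ is symmetric and } R/n^2\to\theta<\infty,
 &&\text{and then } b=\theta\beta.
\end{aligned}
\end{equation}
In particular $R\lesssim n^2$. The choice $R=\sqrt K$ meets these requirements
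in all three cases of Theorem~\ref{thm:main}, because $R/n^2=K^{3/2}/N^2$.

A \emph{strict subflow} is a smooth family $(D_t)$ of closed subsets of $\RR^d$
with smooth compact boundaries, whose outer normal velocity $V$ satisfies
$V<-H+b$ everywhere.

\begin{thm}\label{thm:compare}
Let $(D_t)_{t\in[0,T]}$ be a strict subflow of compact sets, let $\oO$ be a
neighbourhood of $D_0$, and let $\alpha>0$. For each $k_0$ there is an event, of
probability $1-O(R^{-p})$ for every $p$, on whose intersection with $\eE$ the
following holds. If $U^{k_0}\ge\rho_*+\alpha$ on $R\oO$, then for
$2\ell\le k\le TR^2/\tau$,
\[
 U^{k_0+k}\ge\rho_+-O(\delta)
\]
at all points of $RD_{k\tau/R^2}$ at distance at least $3\ell$ from its
boundary. The bounds are uniform in $k_0$ and under translations of the
subflow.
\end{thm}

We also record how the two phases are generated.

\begin{lem}\label{lem:gen}
On $\eE$, the following hold for $k\ge\ell$. We have
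$\rho_--O(\delta)\le\hat U^k\le\rho_++O(\delta)$ everywhere. If
$U^{k_0}\ge\rho_*+\alpha$ on a ball of radius $2\ell^2$, then
$\hat U^{k_0+\lceil\ell\rceil}\ge\rho_+-O(\delta)$ at its centre. If
$U^{k_0}\ge\rho_*+\alpha$ everywhere, then
$\hat U^{k_0+k}\ge\rho_+-O(\delta)$ everywhere.
\end{lem}

\begin{proof}
Suppose that $U^k\ge s$ on a ball. By \eqref{e:U}, the maximum principle and the
tail bound for $p_t$, we have
$\hat U^{k+1}\ge Y_\tau(s)-O(e_n+e^{-\ell})$ on the ball with radius smaller by
$\ell$. So $\hat U^{k+1}$ and $U^{k+1}$ are at least $Y_\tau(s)-\delta$ there.
Iterate the map $s\mapsto Y_\tau(s)-\delta$. Starting from $0$ or from
$\rho_*+\alpha$, it comes within $O(\delta)$ of $\rho_-$ or $\rho_+$,
respectively, in $O(\log R)$ steps, and stays there. The upper bound is proved
in the same way.
\end{proof}

\subsection{Convergence of the density -- proof of Theorems~\ref{thm:main}
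and~\ref{thm:sharp}}

We begin with two observations. First,
\begin{equation}\label{e:initial}
 \sup_x\big|U^0(x)-Y_\tau\big(u_0(x/\sqrt K)\big)\big|\to0
 \quad\text{in probability}.
\end{equation}
Indeed, Hoeffding's inequality and \eqref{e:heat} give
$\|P_t\eta_0-u_0(\cdot/\sqrt K)\|_\infty\to0$ in probability for each $t>0$.
Then \eqref{e:initial} follows from Duhamel's formula for \eqref{e:U},
Theorem~\ref{thm:closure} and Gr\"onwall's inequality.

Second, fix $t>0$ and let $k=\lfloor Kt/\tau\rfloor-1$. Suppose that, with
probability tending to one, $U^k=\rho_++o(1)$ on $\sqrt K\oO$ for an open set
$\oO$. The conditional mean of $\eta_{Kt}$ given $\fF_k$ solves \eqref{e:U} from
$U^k$ for a time less than $\tau$. So it is $\rho_++o(1)$ on $\sqrt K$ times any
compact subset of $\oO$. By \eqref{e:var},
\begin{equation}\label{e:empirical}
 \int\varphi\,\md\mu_t^N\to\rho_+\int\varphi\quad\text{in probability, for
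 continuous $\varphi$ supported in }\oO.
\end{equation}

We shall use the following deterministic fact, which identifies the minimal
barrier with the viscosity solution \cite{BN98} (see also \cite{BS98}). Let
$(\Omega_t)_{t\ge0}$ be subsets of $\RR^d$ with
$\Omega_0\supset\{\phi(0)>0\}$. Suppose that
\begin{equation}\label{e:barrier}
 D_{t_1}\subset\Omega_{t_1}\ \Longrightarrow\ D_{t_2}\subset\Omega_{t_2}
 \qquad\text{for every strict subflow on }[t_1,t_2].
\end{equation}
Then $\Omega_t\supset\{\phi(t)>0\}$ for all $t$. The periodic case follows from
that of bounded initial sets by exhaustion and the stability of viscosity
solutions.

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Take $R=\sqrt K$. Let $\Omega_t$ be the union of all open balls $\oO$ for which
there is $\alpha>0$ with
\[
 \PP\big(U^{\lfloor Kt/\tau\rfloor}\ge\rho_*+\alpha\text{ on }R\oO\big)\to1.
\]
These sets are deterministic, open and periodic. By \eqref{e:initial},
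$\Omega_0\supset\{u_0>\rho_*\}$.

We check \eqref{e:barrier}. If $D_{t_1}$ is compact, cover it by finitely many
such balls. A slightly enlarged and prolonged version of the subflow is still
strict, and Theorem~\ref{thm:compare} applied to it gives
$D_{t_2}\subset\Omega_{t_2}$. If $D_{t_1}$ is unbounded, then
$\Omega_{t_1}=\RR^d$ by periodicity, and Lemma~\ref{lem:gen} gives
$\Omega_{t_2}=\RR^d$. Hence $\Omega_t\supset\{\phi(t)>0\}$.

If $\phi(t,x)>0$, then a fixed closed ball around $x$ lies in $\Omega_s$ for
some $s<t$ as close to $t$ as we wish. Apply Theorem~\ref{thm:compare} to a
shrinking ball. Together with the upper bound of Lemma~\ref{lem:gen}, this
gives the hypothesis of \eqref{e:empirical} near $x$. A partition of unity
completes the proof for the dense phase.

For the other phase, apply this result to $1-\eta$. The defect $\cC$ changes
sign and the wave is reflected, so $\beta$ becomes $-\beta$ and $\phi$ becomes
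$-\phi$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:sharp}]
The second assertion is proved in Appendix~\ref{sec:example}. For the first,
take $R=n^2$, so that $b=\beta$ and $R\ll\sqrt K$. Let $r=2d/\beta$. A ball
whose radius grows from $r$ to $4r$ at speed $\beta/4$ is a strict subflow.

Apply Theorem~\ref{thm:compare} at every lattice point and every starting step.
There are only polynomially many in $R$. So there is $k_1=O(R^2)$ such that,
with probability tending to one, for all $x$ and $k$ and a fixed small
$\alpha$,
\[
 U^k\ge\rho_*+\alpha\text{ on }B(x,2rR)\quad\Longrightarrow\quad
 U^{k+k_1}\ge\rho_*+\alpha\text{ on }B(x,3rR).
\]
By \eqref{e:initial}, $U^0\ge\rho_*+\alpha$ on a ball of radius of order
$\sqrt K$. The radius of such a ball increases by at least $rR/2$ every $k_1$
steps. It therefore covers the torus after $O(\sqrt K\,n^2)=o(K)$ steps. We
conclude by Lemma~\ref{lem:gen} and \eqref{e:empirical}.
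\end{proof}

\section{Analysis of the dual flow}\label{sec:dual}

\subsection{Strategy of the proof}

We want to compare $H_t(\Phi)$ with $\Phi(U_t)$, with constants that do not
depend on the initial configuration. We reveal the randomness backwards from
time $t$. Each occupation variable then gives a martingale, and two of these
jump together only when the sets of sites that determine them are close. The
size of such a jump is a gradient of $H$. We control that gradient by the very
quantity that we are estimating, and close the bound by Gr\"onwall's
inequality.

\subsection{Preliminaries}

Give each bond a Poisson clock of rate $n^2$, at whose rings its two values are
exchanged. Give each site $x$ a clock of rate $\Lambda=\max c$, whose rings we
call \emph{marks}. At a mark, $\eta_x$ is flipped if an independent uniform
variable is less than $c(\eta_{x+\cdot})/\Lambda$.

Fix $t\le2\tau$ and a function $\Phi$ of the sites in a set $A$. For $s\le t$ we
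can write $\Phi(\eta_t)=\Phi_s(\eta_{t-s})$. Here $\Phi_s$ is determined by the
clocks and uniform variables in $(t-s,t]$, and depends on the sites of a
\emph{cluster} $A_s$. The cluster starts from $A$ and is moved by the exchanges.
When it meets a mark at one of its sites $x$, the set $x+Q$ is added to it. The
process
\[
 M_s=H_{t-s}(\Phi_s)
\]
is the conditional mean of $\Phi(\eta_t)$ given the randomness in $(t-s,t]$. It
is thus a martingale of finite variation in $s$, and it jumps only at rings that
touch $A_s$.

Let $X_s,X_s'$ be two sites moved by the exchanges from $x\ne x'$. The negative
correlation inequality \cite[Proposition~VIII.1.7]{Lig85} gives
$\PP(\{X_s,X_s'\}=\{y,y'\})\le q(y)q(y')$, where
$q=p_s(x,\cdot)+p_s(x',\cdot)$. By \eqref{e:heat},
\begin{equation}\label{e:pair}
 \sup_z\PP(X_s-X_s'=z)\lesssim(1+n^2s)^{-d/2}.
\end{equation}
The difference $X_s-X_s'$ is a Markov chain with a symmetric kernel.

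Now consider two clusters $A^1_s,A^2_s$ started from disjoint sets of bounded
size. Let $T$ be the first time at which they intersect, and put
$Z_s=|A_s^1|+|A_s^2|$. Let $E_s$ be the event that $s<T$ and that the clusters
are at distance at most $r_0$.

\begin{lem}\label{lem:cluster}
For every $p$, the following hold.
\begin{enumerate}
\item We have $\EE[Z_s^p;E_s]\lesssim(1+n^2s)^{-d/2}$. If the initial sets are
first moved by independent exchanges for a time $s_0\le1$, the bound becomes
$(1+n^2(s+s_0))^{-d/2}$.
\item The bound improves by a factor $s$ on the event that one of the clusters
has met a mark by time $s$.
\item The sum of $\EE[Z_s^p;E_s]$ over all translates of $A^2$ that are disjoint
from $A^1$ is $O(1)$.
\end{enumerate}
\end{lem}

\begin{proof}
Put a particle on each initial site. Each particle follows the exchanges and
carries its own clock of rate $\Lambda$. When this rings, the particle gives
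birth to one child at each offset in $Q\setminus\{0\}$. The genealogy is then a
Yule type process that is independent of the exchanges. The number $J$ of rings
up to time $s$ satisfies $\EE J^p\lesssim_ps$ for all $p\ge1$.

Up to time $T$ we can realise the clusters inside this system. Each site of a
cluster has one representative particle, whose clock supplies the marks at that
site. A child of a representative becomes a representative if it lands on a site
not yet in the cluster. Then $Z_s\lesssim1+J$. Moreover, the ancestral lines of
two representatives of different clusters do not meet before $T$.

Condition on the genealogy and choose one particle from each family. Kill the
difference of their ancestral lines when it hits $0$. It evolves like $X-X'$,
interrupted by at most $J$ deterministic shifts. Neither a symmetric sub-Markov
kernel nor a shift increases the maximum of a density. One of the intervals
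between shifts has length at least $(s+s_0)/(J+1)$. By \eqref{e:pair}, the two
particles are therefore at distance at most $r_0$, without having met, with
probability
\[
 \lesssim(J+1)^{d/2}\big(1+n^2(s+s_0)\big)^{-d/2}.
\]
Summing over the $O((1+J)^2)$ pairs and averaging proves the first two
assertions. For the third, note that all these kernels have column sums at most
one.
\end{proof}

\subsection{Approximate factorisation}

\begin{prop}\label{prop:factor}
Let $\Phi$ and $\Phi'$ be bounded functions of boundedly many sites. Uniformly
in $\eta$, $t\le2\tau$ and $s_0\in[0,1]$,
\begin{equation}\label{e:factor}
 \big|H_t(S_{s_0}\Phi)-(S_{s_0}\Phi)(U_t)\big|\lesssim
 \int_0^t\frac{(1+n^2(s+s_0))^{-d/2}}{t-s+n^{-2}}\,\md s.
\end{equation}
If $\Phi$ and $\Phi'$ are fixed local functions, with translates $\Phi_x$ and
$\Phi'_y$, then
\begin{equation}\label{e:cov}
 \sup_x\sum_y\big|\Cov_\eta\big(\Phi_x(\eta_t),\Phi'_y(\eta_t)\big)\big|
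 \lesssim\log n.
\end{equation}
\end{prop}

\begin{proof}
Let $v(t)\le1$ be the supremum of $k^{-2}|H_t(\Phi)-\Phi(U_t)|$ over all $k$
and all $[0,1]$-valued functions $\Phi$ of $k$ sites. For such a function, let
$\mathsf d_r(\Phi)$ be the largest change in $H_r(\Phi)$ that is caused by
composing $\Phi$ with one exchange. We have
\begin{equation}\label{e:duhamel}
 U_r=P_r\eta+\int_0^rP_{r-s}H_s(F_\cdot)\,\md s
\end{equation}
and $F$ is bounded. So neighbouring values of $U_r$ differ by
$O((1+n^2r)^{-1/2})$. As $H_r(\Phi)=\Phi(U_r)$ when $k=1$, it follows that
\begin{equation}\label{e:d}
 \mathsf d_r(\Phi)\lesssim(1+n^2r)^{-1/2}+k^2v(r)\mathbf 1_{k\ge2}.
\end{equation}

Let $\Phi$ depend on $x_1,\dots,x_k$. Let $\Phi^i_s$, $A^i_s$ and $M^i_s$ be the
function, cluster and martingale associated with $\eta_{x_i}$. Then
$\Phi(M_0)=\Phi(U_t)$ and $\EE\Phi(M_t)=H_t(\Phi)$.

Stop at the first time that two of the clusters intersect. Two clusters can only
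come to intersect at a mark, and only if they were at distance at most $r_0$.
So the error due to stopping is
$\lesssim\sum_{i<j}\int_0^t\EE[Z^{ij}_s;E^{ij}_s]\,\md s$.

Up to this time, $\Phi(M_s)$ is a martingale plus the second order remainders of
its jumps. Since $\Phi$ is multilinear, a remainder vanishes unless two
coordinates jump together. This happens only at a ring of a bond that joins two
clusters, and then the remainder is $D_iD_j\Phi\,\Delta M^i\Delta M^j$, with
$|D_iD_j\Phi|\le2$. Hence
\begin{equation}\label{e:master}
 |H_t(\Phi)-\Phi(U_t)|\lesssim\sum_{i<j}\int_0^t
 \EE\Big[Z_s^{ij}\big(1+n^2\,\mathsf d_{t-s}(\Phi_s^i)\,
 \mathsf d_{t-s}(\Phi_s^j)\big);E_s^{ij}\Big]\md s.
\end{equation}
A cluster is a single site until it meets a mark. So \eqref{e:d} and
Lemma~\ref{lem:cluster} give
\[
 v(t)\lesssim\int_0^t(1+n^2s)^{-d/2}
 \Big(\frac1{t-s+n^{-2}}+n^2s\,v(t-s)^2\Big)\md s
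 \lesssim\frac{\log(2+n^2t)}{1+n^2t}+\int_0^tv(s)\,\md s.
\]
By Gr\"onwall's inequality,
\begin{equation}\label{e:v}
 v(t)\lesssim\frac{\log(2+n^2t)}{1+n^2t}+\frac{\log^2n}{n^2}
 \lesssim(1+n^2t)^{-1/2}.
\end{equation}
Thus $\mathsf d_r(\Phi)\lesssim k^2(1+n^2r)^{-1/2}$.

The function $S_{s_0}\Phi$ is the average of $\Phi$ composed with a random
permutation of the sites. Inserting the bound on $\mathsf d_r$ in
\eqref{e:master} and using the first assertion of Lemma~\ref{lem:cluster} gives
\eqref{e:factor}.

For \eqref{e:cov}, only boundedly many $y$ give overlapping supports. For the
others, apply the same argument to the product of the two martingales associated
with $\Phi_x$ and $\Phi_y'$. By the third assertion of Lemma~\ref{lem:cluster},
the sum over $y$ is $\lesssim\int_0^t(t-s+n^{-2})^{-1}\md s\lesssim\log n$.
\end{proof}

\section{Proof of Theorems~\ref{thm:closure} and~\ref{thm:conc}}
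\label{sec:props}

\subsection{Proof of Theorem~\ref{thm:closure}}

We split the defect as
\begin{equation}\label{e:split}
 \cC_t(x)=\big[H_t(F_x)-F_x(U_t)\big]+\big[F_x(U_t)-f(U_t(x))\big].
\end{equation}
Both terms are $O((1+n^2t)^{-1/2})$, by \eqref{e:v} and the gradient bound that
follows from \eqref{e:duhamel}. The latter also gives
$\|\nabla_nU_t\|_\infty\lesssim1$ for $t\ge\frac12$. For such $t$,
\eqref{e:factor} with $s_0=0$ bounds the first term by $O(n^{-2})$ if $d\ge3$,
and by $O(n^{-2}\log n)$ if $d=2$.

So the source in \eqref{e:duhamel} is the sum of the Lipschitz function
$F_\cdot(U)$ and a term of order $n^{-2}\log n$. By \eqref{e:heat}, for $t\ge1$
and $0<\sigma\le\frac12$,
\begin{equation}\label{e:C2}
 \|\nabla_n^2(U_t-P_\sigma U_{t-\sigma})\|_\infty
 \lesssim\sigma^{1/2}+n^{-2}\log^2n.
\end{equation}
Hence the second differences of $U_t$ are bounded and asymptotically
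equicontinuous, and $\partial_tU$ is bounded. Moreover, if $U$ converges locally
uniformly to a smooth function, then so do its first and second differences.

The second term of \eqref{e:split} is always $O(n^{-1})$. If $c$ is symmetric,
then $\sum_ii\,D_iF(\rho)=0$, and every invariant matrix is a multiple of the
identity. Taylor's formula, with $\rho=U_t(x)$, then shows that this term equals
\begin{equation}\label{e:taylor}
 n^{-2}\Big(E(\rho)\Delta_nU+\frac{|\nabla_nU|^2}{2d}
 \sum_{i\ne j}(i\cdot j)D_iD_jF(\rho)+o(1)\Big).
\end{equation}
This proves the first assertion.

Now let $d\ge3$, and take $x=0$ to simplify the notation. We show that the first
term of \eqref{e:split} is created in a last layer of time, of length
$s_0=n^{-3/2}$. The operators $S_r$ and $L_G$ preserve the class of bounded
mixtures of functions of boundedly many sites. Duhamel's formula, used twice,
therefore gives
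\[
 e^{s_0\lL}F=S_{s_0}F+\int_0^{s_0}S_{s_0-r}L_GS_rF\,\md r+O(s_0^2).
\]
Apply $H_{t-s_0}$ to both sides. By \eqref{e:factor}, we may replace it by
evaluation at $U_{t-s_0}$. The error is
$O(n^{-2}(n^2s_0)^{1-d/2}+n^{-d}\log n)$ in the first term and $O(s_0n^{-2})$ in
the second.

In the second term, $S_{s_0-r}$ moves each site by $O(n\sqrt{s_0})$ steps on
average, and $U$ is Lipschitz in space and time. So we may drop $S_{s_0-r}$ and
change the time to $t-r$, at a total cost $O(s_0^{3/2})$. All these errors are
$o(n^{-2})$. Thus
\begin{equation}\label{e:layer}
 H_t(F)=(S_{s_0}F)(U_{t-s_0})+\int_0^{s_0}(L_GS_rF)(U_{t-r})\,\md r+o(n^{-2}).
\end{equation}

For multilinear $\Psi$ and any profile $u$, we have
\begin{align*}
 n^2(L_E\Psi)(u)&=\sum_xD_x\Psi(u)\,\Delta_nu_x
 -n^2\sum_{\{x,y\}}(u_x-u_y)^2D_xD_y\Psi(u),\\
 (L_G\Psi)(u)&=\sum_xF_x(u)D_x\Psi(u)+\sum_x\Cov_u(F_x,D_x\Psi).
\end{align*}
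Also $\partial_tU_x=\Delta_nU_x+F_x(U)+O(n^{-2})$. Differentiate
$r\mapsto(S_rF)(U_{t-r})$, integrate over $[0,s_0]$ and insert the result in
\eqref{e:layer}. Up to $o(n^{-2})$, the difference $H_t(F)-F(U_t)$ equals
\[
 \int_0^{s_0}\Big(\sum_x\Cov_U(F_x,D_xS_rF)
 -n^2\sum_{\{x,y\}}(U_x-U_y)^2D_xD_yS_rF(U)\Big)\md r,
\]
where $U=U_{t-r}$.

Write $S_rF$ as an average over permutations. A permutation contributes to the
integrand only if it sends two sites of $Q$ to within distance $r_0$ of each
other. By \eqref{e:pair}, the integrand is therefore $O((1+n^2r)^{-d/2})$. Put
$r=s/n^2$. Dominated convergence and the symmetry of $c$ give
\[
 n^2\big(H_t(F)-F(U_t)\big)=A(\rho)-\tfrac1dG(\rho)|\nabla_nU|^2+o(1).
\]
Adding \eqref{e:taylor} proves the second assertion. \qed

\subsection{Proof of Theorem~\ref{thm:conc}}

Let $X=\sum_y\omega_y\Phi_y(\eta_t)$, where $\Phi$ is $\eta_0$ or $F$. By
\eqref{e:cov}, its variance is $\lesssim\log n\,\|\omega\|_2^2$ for every
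initial configuration and every $t\le2\tau$. This proves \eqref{e:var}.

By the strong Markov property, the same bound holds for the conditional variance
of $X$ at any stopping time. Now consider the martingale
$s\mapsto\EE[X\mid\eta_r,\ r\le s]$. Changing the configuration at a site $z$
changes it by at most a constant times
\[
 \|\omega\|_\infty\sum_y\PP(z\text{ belongs to the cluster of }\Phi_y).
\]
By translation invariance, the sum is the mean size of a cluster, which is
bounded. So the jumps are $O(\|\omega\|_2)$, and the martingale has BMO norm
$\lesssim\sqrt{\log n}\,\|\omega\|_2$. The John--Nirenberg inequality for
martingales \cite[Chapter~VI]{DM82} states that the $L^p$ norm of a centred
martingale is at most $Cp$ times its BMO norm. Hence
\begin{equation}\label{e:JN}
 \|X-\EE X\|_{L^p}\lesssim p\sqrt{\log n}\,\|\omega\|_2.
\end{equation}

By the Markov property we may take $k=0$ and a deterministic $\eta_0$. By
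\eqref{e:duhamel}, $U^1(x)$ is the conditional mean given $\fF_1$ of
\[
 P_\tau\eta_\tau(x)+\int_0^\tau P_{\tau-s}F_\cdot(\eta_{\tau+s})(x)\,\md s.
\]
The inequalities of Jensen and Minkowski, together with \eqref{e:JN} and
\eqref{e:heat}, give
\[
 \|\xi^1(x)\|_{L^p}\lesssim p\sqrt{\log n}
 \Big(n^{-d/2}+\int_0^\tau(1+n^2r)^{-d/4}\md r\Big)
 \lesssim p\sqrt{\log n}\;n^{-(d\wedge3)/2}.
\]
Taking $p$ to be a small multiple of $\log^{3/2}n$, we obtain
$\PP(|\xi^1(x)|>\delta_n)\le\exp(-c'\log^{3/2}n)$ for some $c'>0$. A union bound
over the $N^d$ sites finishes the proof. \qed

\section{Bounding the density from below -- proof of
Theorem~\ref{thm:compare}}\label{sec:barrier}

The kicks $\xi^k$ are only known to be smaller than $\delta\gg1/R$, so a
deterministic barrier cannot absorb them. We add two random correctors to the
barrier. One is a phase $h$, which collects the neutral part of the kicks. The
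other is a profile correction $w$, which collects the decaying part. What
remains is quadratic in the kicks, and is $o(1/R)$.

Put
\[
 \eps=(R\log R)^{-1/2},\qquad J=\lfloor R/\log^2R\rfloor.
\]
Then $\ell^3/R\ll\delta\ll\eps$. Since $R\lesssim n^2$, both $\eps^2$ and
$\eps/n$ are $o(1/R)$.

We work in blocks of $J$ steps. During a block, we freeze the surface
$\Sigma=R\,\partial D_t$, where $t$ corresponds to the start of the block. Near
$\Sigma$, let $z$ be the signed distance, positive inside, and let $y$ be the
nearest point of $\Sigma$. Let $\nu(y)$ be the inner normal, and $H(y)$ the mean
curvature of $\partial D_t$ at $y/R$. The heat semigroup of $\Sigma$ satisfies
\begin{equation}\label{e:surface}
 \|\nabla^jP_s^\Sigma\|_{\infty\to\infty}\lesssim s^{-j/2},\qquad
 j=0,1,2,\quad s\le R^2,
\end{equation}
by scaling from the compact manifold $\partial D_t$. All estimates are uniform
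in $t\in[0,T]$.

If $Re_n\to0$, put $\nN=0$. Otherwise put
\[
 \nN(\cdot\,;\nu)=\int_0^\tau e^{s\aA}
 \Big(g+\frac1{12}\sum_i\nu_i^4\,m''''\Big)\md s.
\]
This function converges exponentially at $\pm\infty$ to constants that do not
depend on $\nu$. Since $\int m''''m'=0$, we have $\Pi\nN=\tau\beta m'$.

We modify $m$ and $\nN$ outside $[-\ell,\ell]$ so that they equal their limits
outside $[-2\ell,2\ell]$, keeping $m$ monotone. This creates errors
$O(R^{-10})$, which we do not mention again.

Call $h:\Sigma\to\RR$ \emph{admissible} if $\|h\|_\infty\le1$ and
$\|\nabla h\|_\infty\le\eps$. We write $m_h$, $m_h'$ and $\nN_h$ for the
functions $m$, $m'$ and $\nN(\cdot\,;\nu(y))$ evaluated at $z-h(y)$. They extend
by constants to all of $\RR^d$. Define
\[
 \pi_hv(y)=\frac{\int v(z,y)\,m'(z-h(y))\,\md z}{\int(m')^2},\qquad
 \gG_h=e^{\tau(\Delta+f'(m_h))}.
\]
We have $\pi_hm_h'=1$ and $\|\gG_hv\|_{C^1}\lesssim\|v\|_\infty$. Lattice
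functions are extended to $\RR^d$ as constants on cells when $\gG_h$ is applied
to them.

\subsection{One step}

\begin{lem}\label{lem:linear}
Let $h$ be admissible, and put $r=\|\pi_hw\|_\infty+\eps\|w\|_{C^1}$. Then
\[
 \|\gG_hw\|_\infty\le C_1e^{-c_1\tau}\|w\|_\infty+O(r),\qquad
 \|\pi_h\gG_hw\|_\infty\lesssim r.
\]
\end{lem}

\begin{proof}
Fix $y_0\in\Sigma$ and let $a=h(y_0)$. Take orthonormal coordinates $(z',y')$
centred at $y_0$, with $z'$ along $\nu(y_0)$. Identify $\Sigma$ near $y_0$ with
its tangent plane by orthogonal projection. Let $\mathrm{II}$ be the second
fundamental form of $\partial D_t$, whose trace is $H$. For
$|z'|,|y'|\le6\ell$,
\[
 z=z'-\frac{\mathrm{II}(y',y')}{2R}+O(\ell^3R^{-2}),\qquad y=y'+O(\ell^2/R).
\]
Therefore
\begin{equation}\label{e:local}
 m_h=m(z'-a)-m'(z'-a)\Big(h(y')-a+\frac{\mathrm{II}(y',y')}{2R}\Big)
 +O\big(\eps^2(1+|y'|)^2\big),
\end{equation}
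and the middle term is $O(\eps(1+|y'|))$.

Let $\gG^0$ be the product of $e^{\tau\aA}$, translated by $a$ and acting in
$z'$, with $e^{\tau\Delta}$ acting in $y'$. By Duhamel's formula and Gaussian
tails,
\begin{equation}\label{e:G0}
 \gG_hw=\gG^0w+O(\eps\|w\|_\infty)\qquad\text{at }(z_0,0),\quad|z_0|\le4\ell.
\end{equation}
The coefficient of the projection of $w(\cdot,y')$ onto $m'(\cdot-a)$ is
$O(r(1+|y'|))$. Both claims now follow at these points from \eqref{e:gap} and
$\Pi e^{\tau\aA}=\Pi$.

At points farther than $4\ell$ from $\Sigma$, the potential is locally the
constant $f'(\rho_\pm)$. This lies in the essential spectrum of $\aA$, so
$e^{\tau f'(\rho_\pm)}\le C_1e^{-c_1\tau}$, and the first claim holds there too.
\end{proof}

\begin{lem}\label{lem:step}
Let $h$ be admissible and let $\|w\|_{C^1}+\|\xi\|_\infty\lesssim\delta$.
Suppose that $U_\tau[\eta]\ge m_h+w+\xi$ on the lattice. Then, uniformly on the
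lattice,
\[
 U_{2\tau}[\eta]\ge m_h-m_h'\Big(P_\tau^\Sigma h-h+\frac{\tau H}R\Big)
 +\gG_h(w+\xi)+n^{-2}\nN_h-o(1/R).
\]
\end{lem}

\begin{proof}
Let $W$ solve $\partial_tW=\Delta_nW+f(W)$ on $[\tau,2\tau]$, with
$W_\tau=m_h+w+\xi$. Fix a lattice point $x_0=(z_0,y_0)$ with $|z_0|\le4\ell$,
and use the coordinates of the previous proof. The other points are treated in
the same way, with $m(z'-a)$ replaced by a constant $\rho_\pm$. The region at
distance more than $\ell$ from $x_0$ has an influence $O(R^{-10})$ on the values
at $x_0$.

\emph{Step 1: expansion of $W$.} The difference $v=W-m(z'-a)$ solves
\[
 \partial_tv=\Delta_nv+f'(m(z'-a))v
 +\frac{n^{-2}}{12}\sum_i\nu_i^4\,m''''(z'-a)+O(v^2+n^{-4}).
\]
By \eqref{e:local} and Gr\"onwall's inequality,
$|v|\lesssim\eps(1+|x-x_0|)$. So the quadratic term contributes $O(\eps^2)$ at
$x_0$.

By the local central limit theorem, $P_t$ and $e^{t\Delta}$ differ by
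$O((1+n^2t)^{-1/2})$ on functions of linear growth, in the corresponding
weighted supremum norm. Duhamel's formula thus lets us replace the linear
lattice flow by $\gG^0$, at a cost $O(\eps/n)$.

Now apply $\gG^0$ to the middle term of \eqref{e:local}. As $\aA m'=0$, the
result at $x_0$ is
\[
 -m'(z_0-a)\big(e^{\tau\Delta}h(y_0)-a+\tau H(y_0)/R\big).
\]
In our coordinates, the metric of $\Sigma$ and its first derivatives are within
$O(\ell^2R^{-2})$ of the Euclidean ones. So we may replace $e^{\tau\Delta}h$ by
$P^\Sigma_\tau h$. By \eqref{e:G0} we may also replace $\gG^0(w+\xi)$ by
$\gG_h(w+\xi)$. Hence $W_{2\tau}(x_0)$ equals the right-hand side of the claim
up to $o(1/R)$, except that the contribution of $g$ to $\nN$ is missing.

\emph{Step 2: the defect.} The difference $Z=U-W$ solves
\[
 \partial_tZ=\Delta_nZ+qZ+\cC_t,\qquad Z_\tau\ge0,
\]
where $q$ is a bounded difference quotient of $f$. Write $Z_{2\tau}(x_0)=I_1+I_2$,
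where $I_1\ge0$ comes from the initial condition and $I_2$ from $\cC$. By
Theorem~\ref{thm:closure}, $|I_2|\lesssim e_n$. This finishes the proof if
$Re_n\to0$.

In the remaining case, we must show that
\[
 n^2Z_{2\tau}(x_0)\ge\int_0^\tau(e^{s\aA}g)(z_0-a)\,\md s-o(1).
\]
Suppose that this fails along some sequence. Then $I_1=O(n^{-2})$. Since
$I_1\gtrsim P_\tau Z_\tau(x_0)$, the function $Z_\tau$ tends to zero in the mean
on every ball around $x_0$.

Translate $x_0$ to the origin and pass to a subsequence. Then $W_\tau$ converges
locally uniformly to a planar wave, or to $\rho_\pm$. As $U_\tau$ is uniformly
Lipschitz, it has the same limit. By Gr\"onwall's inequality, so do $U$ and $W$
on the whole of $[\tau,2\tau]$. Thus $q$ converges to $f'$ evaluated on this
wave, and Theorem~\ref{thm:closure} shows that $n^2\cC$ converges to $g$ on it.
By dominated convergence, $n^2I_2$ differs from the integral above by $o(1)$.
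Since $I_1\ge0$, this is a contradiction.
\end{proof}

\subsection{One block}

Let $\tilde\xi^k$ be $\xi^k\mathbf 1_{\|\xi^k\|_\infty\le\delta_n}$ minus its
conditional mean given $\fF_{k-1}$. These are martingale differences bounded by
$\delta$. By Theorem~\ref{thm:conc}, $\tilde\xi^k=\xi^k+O(n^{-10})$ on $\eE$.

We number the steps from the start of the block. Fix a small $\alpha_0>0$ and a
large constant $C_3$. Define $h^0=0$, $w^0=-C_3\delta$, and recursively
\begin{equation}\label{e:recursion}
\begin{aligned}
 v^k&=\gG_{h^k}(w^k+\tilde\xi^k)+n^{-2}\nN_{h^k}-\alpha_0/R,\\
 h^{k+1}&=P_\tau^\Sigma h^k+\tau H/R-\pi_{h^k}v^k,\\
 w^{k+1}&=v^k-m'_{h^k}\,\pi_{h^k}v^k.
\end{aligned}
\end{equation}
We stop the recursion if $h^k$ ceases to be admissible. Note that $h^k$ and
$w^k$ are $\fF_{k-1}$-measurable.

\begin{prop}\label{prop:block}
There is a constant $C_4$, independent of $C_3$ and $\alpha_0\le1$, such that the
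following holds for large $R$, on an event of probability $1-O(R^{-p})$ for
every $p$. The function $h^k$ is admissible for all $k\le J$, and
\[
 \|w^k\|_{C^1}\lesssim\delta,\qquad \|w^J\|_\infty\le C_4\delta,\qquad
 \Big\|h^J-\frac{J\tau}R(H-b)\Big\|_\infty\le\frac JR\big(C_4\alpha_0+o(1)\big).
\]
On the intersection of this event with $\eE$, the inequality
$\hat U^0\ge m_0+w^0$ implies that $\hat U^k\ge m_{h^k}+w^k$ for all $k\le J$.
Here $m_0=m(z)$.
\end{prop}

\begin{proof}
We argue up to the first $k$ at which $h^k$ is not admissible, and show that no
such $k\le J$ exists.

\emph{The profile corrector.} As long as $\|w^k\|_\infty\le\eps$, we have
$\|h^{k+1}-h^k\|_\infty\lesssim\eps$. Since $\pi_{h^k}w^{k+1}=0$, it follows
that
\[
 \|\pi_{h^{k+1}}w^{k+1}\|_\infty\lesssim\eps\|w^{k+1}\|_\infty.
\]
We also have $\|w^{k+1}\|_\infty\le C_2\|v^k\|_\infty$. By Lemma~\ref{lem:linear}
and the choice of $\tau$, for $k\ge1$,
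\[
 \|w^{k+1}\|_\infty\le\tfrac14\|w^k\|_\infty+O(\eps\|w^k\|_{C^1}+\delta).
\]
Moreover, $\|w^{k+1}\|_{C^1}\lesssim\|w^k\|_\infty+\delta$ for all $k\ge0$. The
norm $\|w\|_\infty+\sqrt\eps\,\|w\|_{C^1}$ is therefore halved at each step
$k\ge1$, up to an additive $O(\delta)$. By induction,
\[
 \|w^k\|_{C^1}\lesssim(2^{-k}C_3+1)\delta,
\]
with a constant independent of $C_3$. This gives both bounds on $w$.

\emph{The phase.} Since $\Pi\nN=\tau\beta m'$, \eqref{e:regime} shows that the
recursion for $h$ has the form
\[
 h^{k+1}=P_\tau^\Sigma h^k+\frac\tau R(H-b)+\zeta^k+r^k,\qquad
 \zeta^k=-\pi_{h^k}\gG_{h^k}\tilde\xi^k.
\]
The $\zeta^k$ are martingale differences. We have
$\|\zeta^k\|_{C^1}+\|r^k\|_{C^1}\lesssim\delta$ for all $k$. For $k\ge1$,
Lemma~\ref{lem:linear} gives
\[
 \|r^k\|_\infty\le\frac{C_4\alpha_0+o(1)}R,
\]
after enlarging $C_4$ if necessary.

Solve this linear recursion. Fix $k\le J$ and $y$, and apply Azuma's inequality
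to $\sum_{j<k-1}P^\Sigma_{(k-1-j)\tau}\zeta^j(y)$ and to its gradient. By
\eqref{e:surface}, the squared bounds on the increments sum to $O(J\delta^2)$
and to $O(\delta^2\log R)$, respectively. So, outside an event of probability
$O(e^{-c'\log^2R})$, these two quantities are at most
\[
 \delta\sqrt J\log R=o(J/R)\qquad\text{and}\qquad\delta\log^2R=o(\eps).
\]
A union bound over $k$ and over a net in $\Sigma$ of mesh $R^{-2}$ makes this
uniform, since \eqref{e:surface} also bounds the second derivatives. The term
$j=k-1$ is $O(\delta)$ in $C^1$.

The remaining terms contribute $O(\delta+\sqrt J/R)=o(\eps)$ to the gradient and
$O(\delta+J/R)=o(1)$ to the supremum. Hence $h^k$ stays admissible. Finally,
$P_s^\Sigma H=H+o(1)$ for $s\le J\tau$, because $J\ll R^2$. This gives the
formula for $h^J$.

\emph{Comparison.} Taylor's formula and \eqref{e:recursion} give
\[
 m_{h^{k+1}}+w^{k+1}
 =m_{h^k}-m'_{h^k}\Big(P_\tau^\Sigma h^k-h^k+\frac{\tau H}R\Big)+v^k+O(\eps^2).
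\]
Suppose that $\hat U^k\ge m_{h^k}+w^k$. Then $U^k\ge m_{h^k}+w^k+\xi^k$, and
Lemma~\ref{lem:step} yields
\[
 \hat U^{k+1}\ge m_{h^{k+1}}+w^{k+1}+\alpha_0/R-o(1/R).
\]
The claim follows by induction.
\end{proof}

\subsection{Iteration}

\begin{proof}[Proof of Theorem~\ref{thm:compare}]
We prolong the subflow slightly beyond $T$. There is $\alpha_1>0$ with
$V\le-H+b-\alpha_1$ along it. Choose $\alpha_0$ with
$C_4\alpha_0\le\tau\alpha_1/2$.

After $\lceil\ell\rceil$ steps, Lemma~\ref{lem:gen} gives
$\hat U\ge\rho_--O(\delta)$ everywhere. It also gives
$\hat U\ge\rho_+-O(\delta)$ on $R$ times a smaller neighbourhood of $D_0$. The
subflow has moved by $o(1)$ in the meantime. So, for a large $C_3\ge C_4$,
\begin{equation}\label{e:restart}
 \hat U\ge m(z)-C_3\delta,
\end{equation}
where $z$ is the signed distance to the current surface $R\,\partial D_t$.

Suppose that \eqref{e:restart} holds at the start of a block. At its end,
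Proposition~\ref{prop:block} gives $\hat U\ge m(z-h^J)-C_3\delta$. During the
block, $t$ increases by $J\tau/R^2$. For $|z|\le3\ell$, the signed distance to
the new surface is therefore
\[
 z+\frac{J\tau}R\big(V(y)+o(1)\big)\le z-h^J(y),
\]
by the choice of $\alpha_0$. Since $m$ is monotone, and constant outside
$[-2\ell,2\ell]$, \eqref{e:restart} holds again for the new surface.

There are $O(R\log^2R)$ blocks, so the events of Proposition~\ref{prop:block}
all occur with probability $1-O(R^{-p})$ for every $p$. Within a block we have
$U^k\ge m_{h^k}-O(\delta)$ with $|h^k|\le1$, and the surface moves by $o(1)$.
This proves the theorem.
\end{proof}

\appendix

\section{Rates with a non-zero forcing}\label{sec:example}

We prove the second assertion of Theorem~\ref{thm:sharp}. For a large constant
$\Lambda_0$, write $\rho+f(\rho)/\Lambda_0$ in the Bernstein basis of degree
three. Its coefficients are
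\[
 \frac{f(0)}{\Lambda_0},\qquad \frac13+O(\Lambda_0^{-1}),\qquad
 \frac23+O(\Lambda_0^{-1}),\qquad 1+\frac{f(1)}{\Lambda_0},
\]
and they lie in $[0,1]$. So there is a symmetric function
$\varpi:\{0,1\}^3\to[0,1]$ whose mean at density $\rho$ is
$\rho+f(\rho)/\Lambda_0$.

Let $\bar\varpi$ be the average of $\varpi(\eta_{i_1},\eta_{i_2},\eta_{i_3})$
over all triples of mutually orthogonal unit vectors of $\ZZ^d$. Define
\[
 c^\lambda(\eta)=\Lambda_0\big(\bar\varpi(1-\eta_0)+(1-\bar\varpi)\eta_0\big)
 +\lambda\sum_{|i|=1}\mathbf 1_{\eta_i\ne\eta_0}.
\]
These rates are symmetric, and
\[
 F=\Lambda_0(\bar\varpi-\eta_0)+\lambda\sum_{|i|=1}(\eta_i-\eta_0).
\]
Hence the reaction term is $f$ for every $\lambda$.

The part of $F$ that involves $\lambda$ is linear in $\eta$, and stays linear
under $e^{sL_E}$. So $B$ and $G$ do not depend on $\lambda$. The coefficient $E$
increases by the constant $\lambda$, which does not affect $\beta$ because
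$\int m''m'=0$.

Let $\chi(\rho)=\rho(1-\rho)$. The function $D_xF^s$ does not depend on
$\eta_x$, and its part involving $\lambda$ is constant. So $A$ increases by
\[
 \lambda\chi(\rho)\int_0^\infty\sum_x\sum_{y:\,|y-x|=1}D_yD_xF^s(\rho)\,\md s
 =2\lambda\chi(\rho)G(\rho).
\]

Let $\gamma\in(0,\infty)$ be the expected total time for which two sites, moved
by the exchanges of $L_E$ from two orthogonal unit vectors, are neighbours.
Every pair of sites that appears in a monomial of $F$ is of this type. It
follows that
\[
 G=\gamma\sum_{i<j}D_iD_jF=\tfrac12\gamma f''.
\]
Therefore
\[
 \frac{\md\beta}{\md\lambda}\int(m')^2
 =\gamma\int_{\rho_-}^{\rho_+}\chi f''\,\md\rho
 =\gamma f'(\rho_+)\big(\chi(\rho_+)-\chi(\rho_-)\big).
\]
In the last step we integrated by parts twice, and used $f(\rho_\pm)=0$,
$\int_{\rho_-}^{\rho_+}f=0$ and $f'(\rho_-)=f'(\rho_+)$. The right-hand side is
non-zero, because $\rho_-+\rho_+=2\rho_*\ne1$. \qed

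\end{document}
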